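\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\cS}{\mathcal{S}}

\title{Traces of spectral multipliers and Weyl's law\\ for maximally subelliptic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L$ be a non-negative, self-adjoint, maximally subelliptic operator of any order on a compact manifold. No equiregularity is assumed. When the underlying vector fields are real analytic, or smooth and generic, we prove that the trace of $m(tL)$ has a complete expansion in rational powers of $t$ and integer powers of $\log t$. We deduce that the zeta function of $L$ is meromorphic on $\mathbb C$, and that the eigenvalues obey a Weyl law with a power saving remainder. The leading coefficient is an integral over the tangent cones of the Carnot--Carath\'eodory geometry. The main step holds for all smooth H\"ormander vector fields: the normalized diagonal of $m(tL)$ becomes smooth on any blow-up that resolves the Nagel--Stein--Wainger determinants.
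\end{abstract}

\section{Introduction}

Let $X$ be a compact connected smooth manifold of dimension $n\ge1$, without boundary, and let $\mu$ be a smooth positive density on it. Fix smooth real vector fields $W_1,\dots,W_\nu$ that satisfy H\"ormander's condition, and give $W_i$ a formal degree $d_i\in\N_+$. We write $(W,d)$ for these data, $\rho$ for their Carnot--Carath\'eodory metric, and $B(x,\delta)$ for its balls. For a list $\alpha$ of elements of $\{1,\dots,\nu\}$, put $W^\alpha=W_{\alpha_1}W_{\alpha_2}\cdots$ and $\deg\alpha=d_{\alpha_1}+d_{\alpha_2}+\cdots$.

Let $\kappa$ be a common multiple of the $d_i$. Throughout, $L$ is a non-negative self-adjoint operator on $L^2(X,\mu)$ whose domain contains $C^\infty(X)$. On $C^\infty(X)$ it has the form
\[
L=\sum_{\deg\alpha,\,\deg\beta\le\kappa}b_{\alpha,\beta}(x)W^\alpha W^\beta,\qquad b_{\alpha,\beta}\in C^\infty(X),
\]
and it is \emph{maximally subelliptic}:
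\[
\sum_{i=1}^\nu\|W_i^{\kappa/d_i}f\|^2\lesssim\langle Lf,f\rangle+\|f\|^2,\qquad f\in C^\infty(X).
\]
Such an operator has an orthonormal basis of smooth eigenfunctions $e_j$, with eigenvalues $\lambda_j\to\infty$. Let $N(\lambda)=\#\{j:\lambda_j\le\lambda\}$.

This class, studied by Street \cite{St} and Zhang \cite{Zh}, contains the sub-Laplacians and the non-negative elliptic operators. Zhang proved that $m(L)$ is a singular integral operator under a Mihlin--H\"ormander condition. Her key lemma bounds the kernels of the dyadic pieces $m(\delta^{2\kappa}L)$ in terms of $\mu(B(x,\delta))$. We replace these bounds, on the diagonal, by complete asymptotics. This extends three basic theorems of elliptic theory: Weyl's law, the expansion of the heat trace, and the meromorphic continuation of the zeta function \cite{Se}. The difficulty is that the order of $\mu(B(x,\delta))$ as $\delta\to0$ depends on $x$, and the eigenfunctions may concentrate on the singular set where it jumps.

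Fix $r\ge\max d_i$ such that the commutators of the $W_i$ of degree at most $r$ span every tangent space. Let $\fg$ be the free Lie algebra on generators $w_i$ of degree $d_i$, divided by the elements of degree greater than $r$. Complete the generators to a basis $w_1,\dots,w_q$ made of commutators, with degrees $d_1,\dots,d_q$, and declare this basis orthonormal. Let $W_1,\dots,W_q$ be the corresponding commutators of vector fields. For $g=\sum g_jw_j$ put
\[
W_g=\sum g_jW_j,\qquad \delta\cdot g=\sum\delta^{d_j}g_jw_j .
\]

\begin{definition}
In a coordinate chart, let $\Delta_I(x,\delta)$ be the $n\times n$ minors of the matrix with columns $\delta^{d_1}W_1(x),\dots,\delta^{d_q}W_q(x)$. For $\delta>0$ put
\[
\Lambda(x,\delta)=\frac{d\mu}{dx}\Big(\sum_I\Delta_I(x,\delta)^2\Big)^{1/2},\qquad
H(x,\delta)=\{g\in\fg:W_{\delta\cdot g}(x)=0\}.
\]
Neither depends on the chart. We regard $H(x,\delta)$ as a point of the Grassmannian $\Gr$ of subspaces of $\fg$ of codimension $n$.
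\end{definition}

By the theorem of Nagel, Stein and Wainger \cite{NSW} (see \cite[Chapter 3]{St} for general degrees),
\begin{equation}\label{nsw}
\mu(B(x,\delta))\approx\Lambda(x,\delta),\qquad 0<\delta\le1 .
\end{equation}

\begin{definition}\label{resolvable}
We call $(W,d)$ \emph{resolvable} if, for some $r$ as above, every point of $X$ has a coordinate neighborhood $U$ with the following property. There are $c>0$, a smooth manifold $Z$ of dimension $n+1$, and a proper smooth map $\pi:Z\to U\times(-c,c)$ that is a diffeomorphism over $\{\delta\neq0\}$. Moreover, each point of $Z$ above $\{\delta=0\}$ is the origin of coordinates $y$ in which
\[
\delta\circ\pi=\pm y^{\mathbf b},\qquad \Delta_I\circ\pi=y^{\mathbf a}\,\widetilde\Delta_I .
\]
Here $\mathbf a,\mathbf b\in\N^{n+1}$, and the $\widetilde\Delta_I$ are smooth and do not all vanish at the origin.
\end{definition}

\begin{proposition}\label{classes}
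$(W,d)$ is resolvable in each of the following cases.
\begin{enumerate}
\item[(a)] Near every point, the $W_i$ are real analytic in some chart.
\item[(b)] $(W,d)$ is equiregular: for each $j$, the commutators of degree at most $j$ span a space of constant dimension.
\item[(c)] $W$ belongs to a certain $C^\infty$-open and dense subset of the set of all $\nu$-tuples of smooth vector fields that satisfy H\"ormander's condition. The subset depends only on $X$ and $d_1,\dots,d_\nu$.
\end{enumerate}
\end{proposition}

In all cases the coefficients $b_{\alpha,\beta}$ and the density $\mu$ are only required to be smooth. We begin with Weyl's law.

\begin{theorem}\label{weyl}
Let $(W,d)$ be resolvable. There are a rational number $\gamma\ge n$ and an integer $0\le k\le n$ such that
\begin{equation}\label{gammak}
\int_X\frac{d\mu(x)}{\mu(B(x,\delta))}\approx\delta^{-\gamma}|\log\delta|^k\qquad(\delta\to0).
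\end{equation}
For every $L$ there are $\epsilon>0$ and a polynomial $\mathcal P$ of degree exactly $k$, with positive leading coefficient, such that
\[
N(\lambda)=\lambda^{\gamma/2\kappa}\,\mathcal P(\log\lambda)+O(\lambda^{\gamma/2\kappa-\epsilon})\qquad(\lambda\to\infty).
\]
\end{theorem}

For sub-Laplacians, M\'etivier \cite{Me} found the leading term in the equiregular case. Fefferman and Phong \cite{FP} showed in general that $N(\delta^{-2})$ is comparable to the integral in \eqref{gammak}. Logarithmic factors already occur in the work of Menikoff and Sj\"ostrand \cite{MS}. Chen, Chen and Li \cite{CCL} used resolution of singularities to get two-sided power-logarithmic bounds for homogeneous H\"ormander operators.

The closest earlier work is that of Colin de Verdi\`ere, Hillairet and Tr\'elat \cite{CHT2}. They find the leading term for sub-Laplacians whose singular set is stratified and which satisfy a nilpotentizability condition. They compute examples outside this class, and conjecture a power-logarithmic law with rational exponent for every real analytic structure. Theorem \ref{weyl} proves this law, with a remainder, for operators of every order. We know of no earlier proof of the leading term in this generality, even for sub-Laplacians. We do not determine the best $\epsilon$.

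The second theorem gives all terms for smooth multipliers, and in particular for the heat trace.

\begin{theorem}\label{expansion}
Let $(W,d)$ be resolvable. There is $\ell\in\N_+$, depending only on $(W,d)$, with the following property. For every $L$, every $f\in C^\infty(X)$ and every $m\in\cS(\R)$, there is a complete asymptotic expansion
\[
\Tr\big(f\,m(tL)\big)\sim\sum_{i=0}^\infty\sum_{j=0}^n c_{i,j}\,t^{-s_i}|\log t|^j\quad(t\to0),\qquad s_i=\frac{\gamma-i/\ell}{2\kappa}.
\]
The function $\zeta_f(s)=\sum_{\lambda_j>0}\lambda_j^{-s}\int f|e_j|^2\,d\mu$ extends meromorphically to $\mathbb C$. Its poles lie among the $s_i$ and have order at most $n+1$.
\end{theorem}

In the equiregular case, the heat expansion and the continuation of $\zeta_f$ are due to Dave and Haller \cite{DH}, after earlier work in the CR setting \cite{BGS}. See \cite{LMSZ} for recent Weyl asymptotics on graded groups. In singular cases, heat trace expansions are obtained in \cite{CHT2} for particular structures, such as those of Grushin and Martinet.

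\begin{example}
On $\mathbb T^3$ take $W_1=\partial_1$, $W_2=\partial_2$ and $W_3=(\sin^2x_1+\psi(x_2))\partial_3$, all of degree $1$, with $\psi\ge0$ smooth. Let $L=-\sum W_i^2$. Then $\Lambda\approx\delta^3(\sin^2x_1+\psi(x_2)+\delta^2)$, so the integral in \eqref{gammak} is comparable to $\delta^{-3}\int(\psi+\delta^2)^{-1/2}dx_2$. For $\psi=\sin^2x_2$ we get $(\gamma,k)=(3,1)$, and for $\psi=\sin^4x_2$ we get $(\gamma,k)=(7/2,0)$. For $\psi=\exp(-1/\sin^2x_2)$ the integral is comparable to $\delta^{-4}|\log\delta|^{-1/2}$. By Lemma \ref{kernel}(c), so is $\Tr e^{-\delta^2L}$. Thus both theorems fail for some smooth $(W,d)$.
\end{example}

The two theorems come from a statement that needs no hypothesis on $(W,d)$. For $m\in\cS(\R)$, define the normalized diagonal
\[
F_m(x,\delta)=\Lambda(x,\delta)\,m(\delta^{2\kappa}L)(x,x),\qquad x\in X,\ 0<\delta\le1 .
\]

\begin{theorem}\label{smooth}
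Let $\mathcal C$ be a closed cube in a Euclidean space, and let $\pi:\mathcal C\to X\times[0,1]$ be a smooth map such that $\{\delta\circ\pi>0\}$ is dense. If $H\circ\pi$ extends to a smooth map $\mathcal C\to\Gr$, then $F_m\circ\pi$ extends to a smooth function on $\mathcal C$.
\end{theorem}

Taking $\pi(\delta)=(x,\delta)$ gives an expansion at each fixed point $x$. For heat kernels of sub-Laplacians this is known \cite{BA,CHT1}. Such expansions are not uniform in $x$, so they cannot be integrated. Theorem \ref{smooth} supplies the uniform statement.

Our last theorem identifies the values of $F_m$ at $\delta=0$, and with them the constant in Weyl's law. Let $G$ be $\fg$ with the Campbell--Hausdorff product. Let $\mathcal T\subset X\times\Gr$ be the compact set of all limits $(x,H)$ of sequences $(x_j,H(x_j,\delta_j))$ with $\delta_j\to0$. Each such $H$ is a subgroup of $G$, and Mohsen \cite{Mo} showed that the spaces $H\backslash G$ describe the tangent cones of the geometry. Give $H\backslash G$ the quotient of the Euclidean measures, and let $o$ be the identity coset. Let $\widehat W_i$ be the generator of right translation by $w_i$. Define
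\[
\widehat L_{x,H}=\sum_{\deg\alpha=\deg\beta=\kappa}b_{\alpha,\beta}(x)\widehat W^\alpha\widehat W^\beta
\]
on the space $\mathcal D$ of functions $v_c(Hg)=\int_Hc(g^{-1}h)\,dh$ with $c\in\cS(G)$.

\begin{theorem}\label{cones}
\begin{enumerate}
\item[(a)] Let $(W,d)$ be arbitrary, and let $(x_j,\delta_j,H(x_j,\delta_j))\to(x,0,H)$. Then $\widehat L_{x,H}$ is non-negative and essentially self-adjoint. For $m\in\cS(\R)$, the operator $m(\widehat L_{x,H})$ has a smooth kernel, and $F_m(x_j,\delta_j)\to m(\widehat L_{x,H})(o,o)$.
\item[(b)] Let $(W,d)$ be resolvable. There is a nonzero finite positive measure $\omega$ on $\mathcal T$, independent of $L$, such that for all $f\in C(X)$, with $\sigma=\gamma/2\kappa$,
\[
\lim_{\lambda\to\infty}\frac{1}{\lambda^\sigma(\log\lambda)^k}\sum_{\lambda_j\le\lambda}\int f|e_j|^2\,d\mu
=\frac{1}{(2\kappa)^k\,\Gamma(\sigma+1)}\int_{\mathcal T}f(x)\,e^{-\widehat L_{x,H}}(o,o)\,d\omega(x,H).
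\]
\end{enumerate}
\end{theorem}

Several tools in the proof are borrowed. Lifting to a free nilpotent group goes back to Rothschild and Stein \cite{RS}. We lift through flows, as do Androulidakis, Mohsen and Yuncken \cite{AMY}, and the map $H(x,\delta)$ is the one used in \cite{AMY,Mo}. The polynomial growth in Lemma \ref{exp} is a form of the functional calculus of Dixmier \cite{Di} and Hulanicki \cite{Hu}. Lemma \ref{mellin} follows Atiyah \cite{At}.

The main obstacle is that the lift of $L$ to $G$ need not be hypoelliptic, so it does not supply a kernel for $m(\delta^{2\kappa}L)$. We truncate $L$ to a bounded operator, which can always be lifted. The truncation error decays faster than any power of the truncation parameter, while the lifted kernels grow only polynomially in it. An interpolation inequality then removes the truncation.

Section \ref{defs} contains the definitions and the kernel estimates that we need. Section \ref{algebra} develops an algebra of lifted operators, and Section \ref{approx} approximates $m(\delta^{2\kappa}L)$ within it. Theorems \ref{smooth} and \ref{cones}(a) are proved in Section \ref{diag}. Theorems \ref{weyl}, \ref{expansion} and \ref{cones}(b) are proved in Section \ref{traces}, and Proposition \ref{classes} in Appendix \ref{app}.

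\section{Definitions and kernel estimates}\label{defs}

We write $\|\cdot\|$ for $L^2$ norms and $L^2$ operator norms. Kernels are taken with respect to $\mu$. For $0<\delta\le1$ put
\[
L_\delta=\delta^{2\kappa}L,\qquad P=P_\delta=I+L_\delta .
\]
Implicit constants never depend on $x$, on $\delta$, or on the parameter $J$ introduced below. From the definition of $\Lambda$,
\begin{equation}\label{lambda}
\delta^{nr}\lesssim\Lambda(x,\delta)\lesssim\delta^n,\qquad \Lambda(x,s\delta)\ge\min(1,s^{nr})\,\Lambda(x,\delta).
\end{equation}

We use maximal subellipticity through Street's Gaussian bound \cite[Chapter 8]{St}, recalled in \cite[Section 3]{Zh}. For $0<t\le1$ the kernel of $e^{-tL}$ is smooth, and with $\rho=\rho(x,y)$,
\begin{equation}\label{gauss}
|W_x^\alpha W_y^\beta e^{-tL}(x,y)|\lesssim_{\alpha,\beta}
\frac{(\rho+t^{1/2\kappa})^{-\deg\alpha-\deg\beta}}{\mu(B(x,\rho+t^{1/2\kappa}))}\exp\Big(-c\big(\rho^{2\kappa}/t\big)^{1/(2\kappa-1)}\Big).
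\end{equation}

\begin{lemma}\label{kernel}
\begin{enumerate}
\item[(a)] $\|\delta^{\deg\alpha}W^\alpha P^{-p}\|\lesssim1$ if $p\in\N$ and $2\kappa p>\deg\alpha$.
\item[(b)] If $p\ge nr$ and $T$ has a smooth kernel, then $\Lambda(x,\delta)|T(x,x)|\lesssim\|P^pTP^p\|$.
\item[(c)] $\Lambda(x,\delta)\,e^{-L_\delta}(x,x)\approx1$ for small $\delta$.
\item[(d)] For $m\in\cS(\R)$, the function $F_m$ is bounded and smooth on $X\times(0,1]$. Each of its derivatives is bounded by a power of $1/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(p-1)!\,P^{-p}=\int_0^\infty s^{p-1}e^{-s}e^{-sL_\delta}\,ds$. By \eqref{gauss} and Schur's test, $\|\delta^{\deg\alpha}W^\alpha e^{-sL_\delta}\|\lesssim\max(1,s^{-\deg\alpha/2\kappa})$. This gives (a).

By \eqref{nsw}, \eqref{lambda} and \eqref{gauss},
\[
\|e^{-sL_\delta}(\cdot,x)\|^2=e^{-2sL_\delta}(x,x)\lesssim\max(1,s^{-nr/2\kappa})\,\Lambda(x,\delta)^{-1}.
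\]
Hence $u_x=P^{-p}(\cdot,x)$ satisfies $\|u_x\|^2\lesssim\Lambda(x,\delta)^{-1}$. Since $T(x,x)=\langle P^pTP^pu_x,u_x\rangle$, (b) follows.

The upper bound in (c) is contained in (b). For the lower bound, let $t=\delta^{2\kappa}/2$. By \eqref{gauss}, $e^{-tL}1=1-\int_0^te^{-sL}L1\,ds=1+O(t)$ uniformly on $X$. If $R$ is a large constant, then $|e^{-tL}(x,\cdot)|$ has integral at most $1/4$ outside $B(x,R\delta)$. So for small $\delta$, the Cauchy--Schwarz inequality gives $1/4\le\mu(B(x,R\delta))^{1/2}e^{-2tL}(x,x)^{1/2}$. This proves (c).

Every differential operator on $X$ is a combination of the $W^\alpha$ with smooth coefficients. By (a) and the Sobolev embedding theorem, the kernel of $m(L_\delta)$ is therefore smooth, with each derivative bounded by a power of $1/\delta$. The operator $\delta\partial_\delta\,m(L_\delta)$ is again a Schwartz function of $L_\delta$. Together with (b) and \eqref{lambda}, this gives (d).
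\end{proof}

On $G$ we have $g^{-1}=-g$, and Lebesgue measure is a Haar measure. Put $Q_G=\sum_{j=1}^qd_j$ and $|g|_G=\max_j|g_j|^{1/d_j}$. Convolution and involution are given by $(c*c')(g')=\int c(g)c'(g^{-1}g')\,dg$ and $c^*(g)=\overline{c(-g)}$.

Write $e^{W_u}x$ for the time one flow of $W_u$, and let $E_x(u)=e^{W_u}x$. The differential of $E_x$ at $0$ is the surjection $u\mapsto W_u(x)$. Its kernel $H_x=H(x,1)$ depends smoothly on $x$. By the inverse function theorem and compactness, we can fix a Euclidean ball $\mathcal U\subset\fg$ about $0$ such that
\begin{equation}\label{slice}
E_x\text{ maps each slice }(u+H_x^\perp)\cap\mathcal U\text{ diffeomorphically onto an open subset of }X.
\end{equation}
In particular $E_x$ is a submersion on $\mathcal U$. Fix a real even $\chi\in C_c^\infty(\mathcal U)$ that equals $1$ near $0$. Fix also a real $\theta\in C_c^\infty(X\times\mathcal U)$ that equals the square root of the $\mu$-Jacobian of $x\mapsto e^{W_u}x$ for $u\in\supp\chi$.

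\begin{definition}
Let $\sA$ be the Fr\'echet space of smooth functions $a(x,\delta,g)$ on $X\times[0,1]\times G$ that decay rapidly in $g$ together with all derivatives. The \emph{leading part} of $a$ is $a^0(x,g)=a(x,0,g)$. For $0<\delta\le1$ put
\[
\Op_\delta(a)f(x)=\int_G\chi(\delta\cdot g)\,a(x,\delta,g)\,f(e^{W_{\delta\cdot g}}x)\,dg .
\]
A family of smooth kernels $(R_\delta)_{0<\delta\le1}$ is \emph{negligible} if all the seminorms $\sup_\delta\delta^{-l}\|R_\delta\|_{C^l(X\times X)}$ are finite. Let $\Psi$ be the set of families $T=(\Op_\delta(a)+R_\delta)_\delta$ with $a\in\sA$ and $R$ negligible. We call $a$ an \emph{amplitude} of $T$. It is not unique.
\end{definition}

\begin{definition}
A family in a Fr\'echet space, indexed by $J\ge1$ and possibly by $t\in\R$, is \emph{tempered} if each continuous seminorm of it is at most $C(J+|t|)^C$. Here $C$ may depend on the seminorm. A family in $\Psi$ is tempered if its amplitudes and negligible parts can be chosen tempered.
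\end{definition}

Continuous linear and bilinear maps preserve tempered families.

\section{An algebra of lifted operators}\label{algebra}

\begin{lemma}\label{calculus}
Let $T,T'\in\Psi$ have amplitudes $a,a'$.
\begin{enumerate}
\item[(a)] $T^*\in\Psi$. It has an amplitude $a^\dagger$ with leading part $(a^0)^*$.
\item[(b)] $TT'\in\Psi$. It has an amplitude $a\#a'$ with leading part $a^0*a'^0$. The operation $\#$ is bilinear and commutes with multiplication by $\delta$.
\item[(c)] For $1\le i\le\nu$, $\delta^{d_i}W_iT\in\Psi$. It has an amplitude with leading part $D_ia^0$, where $D_ic(g)=\partial_s\,c((-sw_i)g)|_{s=0}$.
\item[(d)] For $p,p'\in\N$, $P^pTP^{p'}\in\Psi$ and $\sup_\delta\|P^pTP^{p'}\|<\infty$.
\end{enumerate}
The new amplitudes and negligible parts depend continuously on the old ones, and the supremum in (d) is bounded by seminorms of $a$ and of the negligible part of $T$.
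\end{lemma}

\begin{proof}
We start with two remarks. First, let $\Phi\in C_c^\infty(X\times\fg\times\fg)$ satisfy $\Phi(x,\delta\cdot g,\delta\cdot g')=O(\delta^j)$ for all fixed $x,g,g'$. By Taylor's formula in $\delta$,
\begin{equation}\label{moderate}
\begin{gathered}
\delta^{-j}\Phi(x,\delta\cdot g,\delta\cdot g')\text{ is smooth for }0\le\delta\le1,\\
\text{and all its derivatives have polynomial growth in }(g,g').
\end{gathered}
\end{equation}

Second, the kernel of $\Op_\delta(a)$ is the push-forward of $\chi(u)\,\delta^{-Q_G}a(x,\delta,\delta^{-1}\cdot u)\,du$ under the submersion $E_x$. So it is smooth on $X\times X$, and each $C^l$ norm is bounded by a power of $1/\delta$. Hence the product of an element of $\Psi$ and a negligible family, in either order, is negligible. For the same reason, we change $\Op(a)$ only by a negligible family if we replace $\chi$ by another $\chi_1\in C_c^\infty(\mathcal U)$ that equals $1$ near $0$. Write $\Op^1(a)$ for the result.

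(a) A change of variables gives $\Op_\delta(a)^*=\Op_\delta(a^\dagger)$, where
\[
a^\dagger(x,\delta,g)=\overline{a(e^{W_{\delta\cdot g}}x,\delta,-g)}\;\theta(x,\delta\cdot g)^2 .
\]

(b) By the Campbell--Hausdorff formula, the points $e^{W_{\delta\cdot(g^{-1}g')}}e^{W_{\delta\cdot g}}x$ and $e^{W_{\delta\cdot g'}}x$ differ by $O(\delta^{r+1})$, locally uniformly in $g,g'$. By the implicit function theorem, for $u,v$ in a small ball $\mathcal U'$ there is a smooth $\xi(x,u,v)\in H_x^\perp$ such that $\Xi(x,u,v)=u^{-1}v+\xi(x,u,v)$ satisfies
\[
e^{W_\Xi}e^{W_u}x=e^{W_v}x,\qquad \Xi(x,0,v)=v,\qquad |\xi|\lesssim(|u|_G+|v|_G)^{r+1}.
\]
All $d_j$ are at most $r$, so $|\xi|_G\lesssim(|u|_G+|v|_G)^{1+1/r}$. After shrinking $\mathcal U'$, the map $v\mapsto\Xi$ is a diffeomorphism onto its image, and
\begin{equation}\label{triangle}
|v|_G\lesssim|u|_G+|\Xi|_G .
\end{equation}
Choose $\chi_1$ with support so small that, for $u\in\supp\chi_1$, this image contains $\supp\chi_1$, and the preimage of $\supp\chi_1$ lies in a fixed compact subset of $\mathcal U'$ on which $\chi=1$.

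From now on evaluate $\Xi$ and $\partial_v\Xi$ at $(x,\delta\cdot g,\delta\cdot g')$, and put $h=\delta^{-1}\cdot\Xi$. For $\delta\cdot g\in\supp\chi_1$, the change of variables from $h$ to $g'$ gives
\begin{equation}\label{shift}
\begin{gathered}
\big(\Op^1_\delta(a')f\big)(e^{W_{\delta\cdot g}}x)=\int c(x,\delta,g,g')\,f(e^{W_{\delta\cdot g'}}x)\,dg',\\
c=\chi_1(\Xi)\;a'(e^{W_{\delta\cdot g}}x,\delta,h)\;|\det\partial_v\Xi| .
\end{gathered}
\end{equation}
By \eqref{moderate}, $h$ is smooth up to $\delta=0$, where it equals $g^{-1}g'$, and its derivatives grow polynomially on the support of $c$. By \eqref{triangle}, $|g'|_G\lesssim|g|_G+|h|_G$ there. So each derivative of $c$ decays rapidly in $g'$, at the cost of polynomial growth in $g$. Also $c(x,0,g,g')=a'^0(x,g^{-1}g')$. Therefore
\[
(a\#a')(x,\delta,g')=\int\chi_1(\delta\cdot g)\,a(x,\delta,g)\,c(x,\delta,g,g')\,dg
\]
belongs to $\sA$, has the stated properties, and satisfies $\Op^1(a)\Op^1(a')=\Op(a\#a')$.

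(c) Differentiate \eqref{shift}, with $a$ in place of $a'$, with respect to $g_i$ at $g=0$.

(d) $\Psi$ is stable under left multiplication by smooth functions of $(x,\delta)$. By (c) it is stable under left multiplication by $P$, and by (a) also under right multiplication by $P$. Finally, Minkowski's inequality gives $\|\Op_\delta(a)\|\lesssim\int\sup_{x,\delta}|a(x,\delta,g)|\,dg$.
\end{proof}

\begin{lemma}\label{exp}
Let $A$ and $T$ be tempered families in $\Psi$, indexed by $J$, with $A$ self-adjoint. Let $M,p\in\N$. There are a tempered family $c(t)\in\sA$, indexed by $(J,t)$ and continuous in $t$, and a constant $C$, such that
\[
\big\|\big(e^{itA}T-\Op_\delta(c(t))\big)P^p\big\|\le C\,\delta^M(J+|t|)^C .
\]
\end{lemma}

\begin{proof}
Let $a$ be an amplitude of $A$. Replacing it by $(a+a^\dagger)/2$, we may assume $(a^0)^*=a^0$.

\emph{The model equation.} Let $\varrho(t)\in\sA$ be tempered and continuous in $t$. We claim that
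\begin{equation}\label{model}
\partial_tv-i\,a^0*v=-\varrho,\qquad v(0)=0,
\end{equation}
has a tempered solution $v(t)\in\sA$. The convolution is in $g$, with $x$ and $\delta$ as parameters.

The topology of $\sA$ is given by the seminorms $\sup_{x,\delta}\|\varphi D\partial^\beta v\|_{L^2(G)}$. Here $\varphi$ is a homogeneous polynomial on $G$, $D$ is a left-invariant differential operator, and $\partial^\beta$ is a derivative in $(x,\delta)$ in local coordinates. We have $D(a^0*v)=a^0*Dv$. We also have $\varphi(gh)=\varphi(h)+\sum\varphi'(g)\varphi''(h)$, where each $\varphi''$ has lower homogeneous degree than $\varphi$. Hence
\[
\varphi D\partial^\beta(a^0*v)=a^0*(\varphi D\partial^\beta v)+\sum(\varphi'\partial^{\beta'}a^0)*(\varphi''D\partial^{\beta''}v),
\]
a finite sum in which $\deg\varphi''+|\beta''|<\deg\varphi+|\beta|$. By Young's inequality, the exponential series of $v\mapsto a^0*v$ converges on $\sA$, so \eqref{model} has a solution.

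Left convolution with $a^0(x,\cdot)$ is self-adjoint on $L^2(G)$, so it generates a unitary group. By Duhamel's formula, $\|\varphi D\partial^\beta v(t)\|_{L^2(G)}$ is at most the time integral of the $L^2$ norms of $\varphi D\partial^\beta\varrho$ and of the terms of the last sum. Induction on $\deg\varphi+|\beta|$ proves the claim.

\emph{Iteration.} Let $b$ be an amplitude of $T$. For each $j\in\N$ we construct tempered $c,\varrho$ with
\[
\partial_tc-i\,a\#c=\delta^j\varrho,\qquad c(0)=b .
\]
For $j=0$ take $c(t)=b$. Given $c$ and $\varrho$ for some $j$, solve \eqref{model} and replace $c$ by $c+\delta^jv$. The new right side is $i\delta^j(a^0*v-a\#v)$. The function $a^0*v-a\#v$ vanishes at $\delta=0$, so it is $\delta$ times a tempered family in $\sA$. This completes the step.

Now take $j=M$. By Lemma \ref{calculus}, $(\partial_t-iA)\Op_\delta(c)$ is $\delta^M$ times a tempered family in $\Psi$, and $\Op_\delta(c(0))-T$ is negligible and tempered. The estimate follows from Duhamel's formula, the unitarity of $e^{itA}$, and Lemma \ref{calculus}(d).
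\end{proof}

\section{Approximating spectral multipliers}\label{approx}

Fix a real even $\phi\in\cS(\fg)$ with integral $1$ whose moments of positive order all vanish. Put $\phi_J(g)=J^{Q_G}\phi(J\cdot g)$, and
\[
S_J=\Op_\delta(s_J),\qquad s_J(x,\delta,g)=\phi_J(g)\,\theta(x,\delta\cdot g).
\]
This is a tempered family in $\Psi$, with leading part $\phi_J$.

\begin{lemma}\label{identity}
$S_J$ is self-adjoint. For $p,p'\in\N$ and $K\in\N_+$,
\[
\|P^pS_JP^{p'}\|\lesssim J^{2\kappa(p+p')},\qquad \|(I-S_J)P^{-Kr}\|\lesssim_K J^{-K}.
\]
\end{lemma}

\begin{proof}
Let $\varepsilon=\delta/J$ and $V_u=W_u+\frac12\operatorname{div}_\mu W_u$. Then $V_u$ is skew-adjoint and linear in $u$, and
\[
S_J=\int\chi(\varepsilon\cdot g)\,\phi(g)\,e^{V_{\varepsilon\cdot g}}\,dg=\Op_\varepsilon(s_1).
\]
Since $\chi$ and $\phi$ are real and even, $S_J$ is self-adjoint. By Lemma \ref{calculus}(d), $\|P_\varepsilon^pS_JP_\varepsilon^{p'}\|\lesssim1$. The first bound follows, because $\|P_\delta P_\varepsilon^{-1}\|\le J^{2\kappa}$.

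Replacing $\chi$ by $1$ changes $S_J$ by $O(\varepsilon^K)$ in norm. Expand $e^{V_{\varepsilon\cdot g}}$ by Taylor's formula to order $K$. The terms of degrees $1,\dots,K-1$ integrate to zero against $\phi$. So for smooth $f$,
\[
\|(I-S_J)f\|\lesssim\varepsilon^K\|f\|+\int|\phi(g)|\,\|V_{\varepsilon\cdot g}^Kf\|\,dg
\lesssim J^{-K}\sum_{\deg\alpha\le Kr}\|\delta^{\deg\alpha}W^\alpha f\| .
\]
Now apply Lemma \ref{kernel}(a).
\end{proof}

\begin{proposition}\label{key}
Let $m\in\cS(\R)$ and $p\in\N$. For every $K$,
\begin{equation}\label{sandwich}
\big\|P^p\big(m(L_\delta)-S_Jm(L_\delta)S_J\big)P^p\big\|\lesssim_KJ^{-K}.
\end{equation}
Moreover, for each $M\in\N$ there are a tempered family $a_J\in\sA$ and a constant $C_1$, both independent of $K$, such that for every $K$,
\begin{equation}\label{keyest}
\big\|P^p\big(m(L_\delta)-\Op_\delta(a_J)\big)P^p\big\|\le C_KJ^{-K}+C_1\delta^MJ^{C_1}.
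\end{equation}
\end{proposition}

\begin{proof}
Let $v=(I-S_J)m(L_\delta)f$. By Lemma \ref{identity}, $\|v\|\lesssim_KJ^{-K}\|f\|$ for every $K$, and $\|P^{2p}v\|\lesssim J^{4\kappa p}\|f\|$. Since $\|P^pv\|^2\le\|v\|\,\|P^{2p}v\|$, we get $\|P^p(I-S_J)m(L_\delta)\|\lesssim_KJ^{-K}$ for every $K$ and every $m\in\cS(\R)$. This estimate and its adjoint give \eqref{sandwich}, because
\[
m(L_\delta)-S_Jm(L_\delta)S_J=(I-S_J)m(L_\delta)+S_Jm(L_\delta)(I-S_J).
\]

Next we truncate $L_\delta$ at a finer scale. Let
\[
J'=J^{2\kappa r+1},\qquad A=S_{J'}L_\delta S_{J'} .
\]
Then $A$ is a self-adjoint tempered family in $\Psi$. We have $L_\delta-A=(I-S_{J'})L_\delta+S_{J'}L_\delta(I-S_{J'})$, so Lemma \ref{identity} gives $\|(L_\delta-A)P^{-Kr-1}\|\lesssim_K(J')^{2\kappa-K}$. By Duhamel's formula,
\[
\|(e^{itL_\delta}-e^{itA})P^{-Kr-1}\|\lesssim_K|t|\,(J')^{2\kappa-K}.
\]
Write $m(\lambda)=\frac1{2\pi}\int\hat m(t)e^{it\lambda}\,dt$, and use Lemma \ref{identity} again:
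\begin{align*}
\big\|P^pS_J\big(m(L_\delta)-m(A)\big)S_JP^p\big\|
&\le\|P^pS_J\|\,\big\|\big(m(L_\delta)-m(A)\big)P^{-Kr-1}\big\|\,\|P^{Kr+1}S_JP^p\|\\
&\lesssim_KJ^{2\kappa p}\,J^{(2\kappa r+1)(2\kappa-K)}\,J^{2\kappa(Kr+1+p)} .
\end{align*}
The total exponent is $-K$ plus a constant independent of $K$. With \eqref{sandwich}, this shows that
\[
\big\|P^p\big(m(L_\delta)-S_Jm(A)S_J\big)P^p\big\|\lesssim_KJ^{-K}\quad\text{for every }K.
\]

Finally, apply Lemma \ref{exp} with $T=S_J$, and put $a_J=\frac1{2\pi}\int\hat m(t)\,s_J\#c(t)\,dt$. This family is tempered, since $\hat m$ decays rapidly. By Lemmas \ref{calculus}, \ref{exp} and \ref{identity},
\[
\big\|P^p\big(S_Jm(A)S_J-\Op_\delta(a_J)\big)P^p\big\|\le C_1\delta^MJ^{C_1}.\qedhere
\]
\end{proof}

\section{The kernel on the diagonal}\label{diag}

The diagonal of a lifted operator is an integral over a linear subspace. This is how $H(x,\delta)$ enters.

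\begin{lemma}\label{radon}
There is a continuous linear map $\mathcal R:\sA\to C^\infty(X\times[0,1]\times\Gr)$ such that
\[
\Lambda(x,\delta)\,\Op_\delta(a)(x,x)=\mathcal Ra\big(x,\delta,H(x,\delta)\big),\qquad
\mathcal Ra(x,0,H)=\int_Ha^0(x,h)\,dh .
\]
\end{lemma}

\begin{proof}
If $u\in H_x$, then $W_u$ vanishes at $x$, so $E_x(u)=x$. Each nonempty slice in \eqref{slice} meets $H_x\cap\mathcal U$. Hence $E_x^{-1}(x)\cap\mathcal U=H_x\cap\mathcal U$.

For $u$ in this set, $dE_x(u)$ and $dE_x(0)$ are surjections onto $T_xX$ with the same kernel $H_x$. Let $\tau(x,u)$ be the absolute Jacobian of $dE_x(0)$ on $H_x^\perp$ divided by that of $dE_x(u)$. Extend $\tau$ smoothly to $X\times\mathcal U$ by orthogonal projection onto $H_x$. Note that $\tau(x,0)=1$.

Let $\boldsymbol\delta_x$ be the Dirac function at $0\in T_xX$, relative to the density $\mu(x)$. The push-forward description of the kernel gives
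\begin{align*}
\Op_\delta(a)(x,x)&=\int\boldsymbol\delta_x\big(W_u(x)\big)\,(\chi\tau)(x,u)\,\delta^{-Q_G}a(x,\delta,\delta^{-1}\cdot u)\,du\\
&=\int\boldsymbol\delta_x\big(W_{\delta\cdot g}(x)\big)\,(\chi\tau)(x,\delta\cdot g)\,a(x,\delta,g)\,dg .
\end{align*}
By the Cauchy--Binet formula, the linear map $g\mapsto W_{\delta\cdot g}(x)$ has Jacobian $\Lambda(x,\delta)$ on $H(x,\delta)^\perp$. So both identities hold with
\[
\mathcal Ra(x,\delta,H)=\int_H(\chi\tau)(x,\delta\cdot h)\,a(x,\delta,h)\,dh .
\]
The integrand belongs to $\sA$. Write $H$ locally as a smooth family of rotations of a fixed subspace. Differentiating under the integral then shows that $\mathcal Ra$ is smooth and that $\mathcal R$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Write $F$ and $\delta$ for $F_m\circ\pi$ and $\delta\circ\pi$, and fix $l\in\N_+$. By Lemma \ref{kernel}(d), there is an integer $C_0\ge2l$ such that the derivatives of $F$ of order at most $2l$ are $O(\delta^{-C_0})$.

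Apply Proposition \ref{key} with $p=nr$ and $M=2C_0+1$, and put $F^J=(\mathcal Ra_J)\circ(\pi,H\circ\pi)$. By hypothesis $F^J\in C^\infty(\mathcal C)$, and $\|F^J\|_{C^{2l}}\lesssim J^{C_2}$ for some $C_2\ge0$. By Lemmas \ref{kernel}(b) and \ref{radon}, for every $K$,
\[
|F-F^J|\lesssim_KJ^{-K}+\delta^MJ^{C_1}\quad\text{on }\{\delta>0\}.
\]

Let $\eta$ be smooth, with $\eta=1$ on $[0,1/2]$ and $\eta=0$ on $[1,\infty)$. Put $C_3=C_1+C_2+1$ and $C_4=2C_0C_3+C_2$, and define
\[
G^J=\eta(J^{C_3}\delta)\,F^J+\big(1-\eta(J^{C_3}\delta)\big)\,F\in C^\infty(\mathcal C).
\]
Then $\|G^J\|_{C^{2l}}\lesssim J^{C_4}$. The function $G^J$ differs from $F$ only where $\delta\le J^{-C_3}$, and $C_1-C_3M=-C_4-1$. Taking $K=C_4+1$, we get $|G^J-F|\lesssim J^{-C_4-1}$ on $\{\delta>0\}$.

This set is dense, so $\|G^{2J}-G^J\|_{C^0}\lesssim J^{-C_4-1}$. The interpolation inequality $\|u\|_{C^l}^2\lesssim\|u\|_{C^0}\|u\|_{C^{2l}}$ on the cube gives
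\[
\|G^{2J}-G^J\|_{C^l}\lesssim J^{-1/2}.
\]
Hence $G^{2^j}$ converges in $C^l(\mathcal C)$ to an extension of $F$. A continuous extension is unique and $l$ is arbitrary, so the extension is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}(a)]
We first check that $H$ is a subalgebra. Let $g_j,g_j'\in H(x_j,\delta_j)$ converge to $g,g'\in H$. The field $[W_{\delta_j\cdot g_j},W_{\delta_j\cdot g_j'}]$ vanishes at $x_j$, and it equals $W_{\delta_j\cdot[g_j,g_j']}+O(\delta_j^{r+1})$. The map $g\mapsto W_{\delta\cdot g}(x)$ has a right inverse of norm $O(\delta^{-r})$. So $[g_j,g_j']$ lies within $O(\delta_j)$ of $H(x_j,\delta_j)$, and $[g,g']\in H$.

Write $\widehat L=\widehat L_{x,H}$ and $L_j=L_{\delta_j}$. The space $\mathcal D$ contains $C_c^\infty(H\backslash G)$, and direct computation gives
\[
\widehat W_iv_c=v_{D_ic},\qquad \langle v_c,v_{c'}\rangle=\int_H(c'^**c)(h)\,dh .
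\]
Say that a sequence $u_j\in L^2(X)$ \emph{represents} $v\in\mathcal D$ if $u_j=\Lambda(x_j,\delta_j)^{1/2}T_{\delta_j}(\cdot,x_j)$, where $T\in\Psi$ has an amplitude $a$ with $v=v_{a^0(x,\cdot)}$. Every $v\in\mathcal D$ is represented by some sequence. Let $u_j,u_j'$ represent $v,v'$. Lemmas \ref{calculus} and \ref{radon} show that:
\begin{itemize}
\item $\langle u_j,u_j'\rangle\to\langle v,v'\rangle$;
\item $\delta_j^{d_i}W_iu_j$ represents $\widehat W_iv$, and $L_ju_j$ represents $\widehat Lv$;
\item for $T'\in\Psi$, the sequence $T'_{\delta_j}u_j$ represents an element of $\mathcal D$.
\end{itemize}
In particular $\widehat L$ is symmetric and non-negative.

Let $z\notin\R$ and $\varepsilon>0$, and let $u_j$ represent $v$. Choose $m_0\in\cS(\R)$ with $|(\lambda-z)m_0(\lambda)-1|\le\varepsilon(1+\lambda)$ for $\lambda\ge0$. By \eqref{keyest} with $M=p=1$ and $J$ large, there is $T'\in\Psi$ with $\limsup_{\delta\to0}\|P(m_0(L_\delta)-T'_\delta)\|\le\varepsilon$. The sequence $u_j'=T'_{\delta_j}u_j$ represents some $v'\in\mathcal D$. Since $\|(I+L_j)u_j\|$ is bounded,
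\[
\|(\widehat L-z)v'-v\|=\lim_j\|(L_j-z)u_j'-u_j\|\lesssim_{z,v}\varepsilon .
\]
So $\widehat L-z$ has dense range, and $\widehat L$ is essentially self-adjoint.

The same estimate shows that $\|(\widehat L-z)^{-1}v-v'\|$ and $\limsup_j\|(L_j-z)^{-1}u_j-u_j'\|$ are $O(\varepsilon)$. Hence $\langle(L_j-z)^{-1}u_j,u_j\rangle\to\langle(\widehat L-z)^{-1}v,v\rangle$. The functions $(\lambda-z)^{-1}$ span a dense subspace of $C_0(\R)$. By polarization,
\begin{equation}\label{weak}
\langle m(L_j)u_j,u_j'\rangle\to\langle m(\widehat L)v,v'\rangle\qquad(m\in\cS(\R))
\end{equation}
whenever $u_j,u_j'$ represent $v,v'$.

By Lemma \ref{kernel}(a), $\|\delta^{\deg\alpha+\deg\beta}(W^\alpha)^*m(L_\delta)W^\beta\|\lesssim1$. So \eqref{weak} gives
\[
|\langle m(\widehat L)\widehat W^\beta v,\widehat W^\alpha v'\rangle|\lesssim_{\alpha,\beta}\|v\|\,\|v'\| .
\]
The $\widehat W_i$ satisfy H\"ormander's condition, so $m(\widehat L)$ has a smooth kernel, by the Sobolev embedding theorem.

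Finally, apply \eqref{weak} to the sequence defined by $T=S_J$, which represents $v_{\phi_J}$. With \eqref{sandwich} and Lemma \ref{kernel}(b), this gives
\[
\limsup_j\big|F_m(x_j,\delta_j)-\langle m(\widehat L)v_{\phi_J},v_{\phi_J}\rangle\big|\lesssim J^{-1}.
\]
Split $\phi_J=\chi\phi_J+(1-\chi)\phi_J$. The second part tends to $0$ in $\cS(G)$ faster than any power of $J$, while $\|v_{\phi_J}\|$ grows at most polynomially. The functions $v_{\chi\phi_J}$ have a fixed compact support and form an approximate identity at $o$. Hence $\langle m(\widehat L)v_{\phi_J},v_{\phi_J}\rangle\to m(\widehat L)(o,o)$ as $J\to\infty$.
\end{proof}

\section{Traces and Weyl's law}\label{traces}

In this section $(W,d)$ is resolvable. For a bounded function $\Phi$ on $X\times(0,1]$, put
\[
\mathcal I_\Phi(\delta)=\int_X\frac{\Phi(x,\delta)}{\Lambda(x,\delta)}\,d\mu(x).
\]
Thus $\Tr(f\,m(L_\delta))=\mathcal I_{fF_m}(\delta)$.

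\begin{lemma}\label{mellin}
There is $\ell\in\N_+$, depending only on $(W,d)$, with the following property. Let $\Phi=fF_m$ with $f\in C^\infty(X)$ and $m\in\cS(\R)$, or let $\Phi=\psi(x,H(x,\delta))$ with $\psi\in C^\infty(X\times\Gr)$. Then
\[
\mathcal I_\Phi(\delta)\sim\sum_{a\in\ell^{-1}\mathbb Z,\ a\le nr}\ \sum_{j=0}^nc_{a,j}\,\delta^{-a}|\log\delta|^j\qquad(\delta\to0).
\]
\end{lemma}

\begin{proof}
By a partition of unity on $X$, we may assume that $\Phi$ is supported over a compact subset $U'$ of a chart $U$ as in Definition \ref{resolvable}. Since $\pi$ is proper, finitely many small cubes in the coordinates $y$ cover $\pi^{-1}(U'\times[-c',c'])$ for some $c'>0$. Let $\eta$ be smooth, equal to $1$ near $0$, and supported in $(-c',c')$. By \eqref{lambda}, the function
\[
\mathcal M(s)=\int_0^\infty\delta^{s-1}\eta(\delta)\,\mathcal I_\Phi(\delta)\,d\delta
\]
is holomorphic for $\operatorname{Re}s>nr$.

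Pull this integral back by $\pi$, insert a partition of unity, and split each cube into orthants. Only the orthants on which $\delta\circ\pi\ge0$ contribute. After changing signs, each is a cube $\mathcal C=[0,c_0]^{n+1}$ on which $\delta\circ\pi=y^{\mathbf b}$. On $\mathcal C$ we have the following.
\begin{itemize}
\item $\Lambda\circ\pi$ is $y^{\mathbf a}$ times a positive smooth function. Since $\Lambda>0$ for $\delta>0$, we have $\mathbf a_i=0$ whenever $\mathbf b_i=0$.
\item The Pl\"ucker coordinates of $H(x,\delta)^\perp$ are the $\Delta_I$. After pulling back they are proportional to the $\widetilde\Delta_I$, so $H\circ\pi$ extends smoothly to $\mathcal C$. By Theorem \ref{smooth}, so does $\Phi\circ\pi$.
\item The Jacobian of $\pi$ does not vanish inside $\mathcal C$, so its absolute value is smooth on $\mathcal C$.
\end{itemize}
Hence $\mathcal M(s)$ is a finite sum of integrals
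\[
\int_{\mathcal C}y^{(s-1)\mathbf b-\mathbf a}\,u(y)\,dy,
\]
where $u\in C^\infty(\mathcal C)$ vanishes near the faces $y_i=c_0$.

Integrate by parts repeatedly in each $y_i$ with $\mathbf b_i>0$. There is at least one such variable. This continues $\mathcal M$ meromorphically to $\mathbb C$, with rapid decay as $|\operatorname{Im}s|\to\infty$ in each vertical strip. The poles have order at most $n+1$. They lie in $\ell^{-1}\mathbb Z$, where $\ell$ is a common multiple of all the nonzero $\mathbf b_i$ that occur. The lemma follows from Mellin inversion and a shift of the contour.
\end{proof}

Take $\Phi=1$. The function $\mathcal I_1$ is positive and $\mathcal I_1\gtrsim\delta^{-n}$, so its expansion has a first nonzero term:
\begin{equation}\label{volume}
\mathcal I_1(\delta)=(C+o(1))\,\delta^{-\gamma}|\log\delta|^k,\qquad C>0,\quad\gamma\in\ell^{-1}\mathbb Z,\quad\gamma\ge n,\quad0\le k\le n .
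\end{equation}
By \eqref{nsw}, this proves \eqref{gammak}. Put $\sigma=\gamma/2\kappa$.

\begin{proof}[Proof of Theorem \ref{expansion}]
Since $F_m$ is bounded, $\Tr(f\,m(L_\delta))=O(\mathcal I_1(\delta))$. So Lemma \ref{mellin}, with $t=\delta^{2\kappa}$, gives the stated expansion.

Let $\Pi$ be the projection onto $\ker L$, and put $\widetilde m(s)=\int_0^\infty m(t)t^{s-1}\,dt$. For large $\operatorname{Re}s$,
\begin{equation}\label{zeta}
\int_0^\infty t^{s-1}\big[\Tr(f\,m(tL))-m(0)\Tr(f\Pi)\big]\,dt=\widetilde m(s)\,\zeta_f(s).
\end{equation}
The bracket decays rapidly as $t\to\infty$. So the expansion continues the left side meromorphically to $\mathbb C$. A term $t^{-a}|\log t|^j$ contributes the polar part $j!\,(s-a)^{-j-1}$. Take $m(\lambda)=e^{-\lambda}$ for $\lambda\ge0$. Then $\widetilde m=\Gamma$, and $1/\Gamma$ is entire. The claims about $\zeta_f$ follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
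Write $\zeta=\zeta_1$. By Lemma \ref{kernel}(c) and \eqref{volume}, $\Tr e^{-tL}\approx t^{-\sigma}|\log t|^k$. So $\zeta$ has a pole of order exactly $k+1$ at $\sigma$, with positive leading coefficient. Define $\mathcal P$ by
\[
\lambda^\sigma\mathcal P(\log\lambda)=\Res_{s=\sigma}\frac{\lambda^s\zeta(s)}{s}.
\]
It has degree $k$ and positive leading coefficient.

Let $\epsilon_0=1/(4\kappa\ell)$. By Theorem \ref{expansion} and \eqref{zeta}, for each $m\in\cS(\R)$ the quantity
\[
\lambda^{\epsilon_0-\sigma}\Big(\Tr m(L/\lambda)-\Res_{s=\sigma}\lambda^s\,\widetilde m(s)\,\zeta(s)\Big)
\]
is bounded for $\lambda\ge1$. For each $\lambda$ it is a continuous linear functional of $m$. By the Banach--Steinhaus theorem, it is bounded by a single Schwartz seminorm of $m$, uniformly in $\lambda\ge1$. Let $l$ be the number of derivatives in this seminorm.

For $0<h<1/2$, choose smooth $m_\pm$ supported in $[-1,2]$, with derivatives of order $j$ bounded by $O(h^{-j})$, such that on $[0,\infty)$
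\[
\mathbf 1_{[0,1-h]}\le m_-\le\mathbf 1_{[0,1]}\le m_+\le\mathbf 1_{[0,1+h]} .
\]
Then $\Tr m_-(L/\lambda)\le N(\lambda)\le\Tr m_+(L/\lambda)$. Also $\widetilde m_\pm(s)=1/s+O(h)$, uniformly in a complex neighborhood of $\sigma$. Therefore
\[
N(\lambda)=\lambda^\sigma\mathcal P(\log\lambda)+O\big(h\,\lambda^\sigma(\log\lambda)^k+h^{-l}\lambda^{\sigma-\epsilon_0}\big).
\]
Take $h=\lambda^{-\epsilon_0/(l+1)}$. The theorem follows for any $\epsilon<\epsilon_0/(l+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}(b)]
Push the measure $\delta^\gamma|\log\delta|^{-k}\Lambda(x,\delta)^{-1}d\mu(x)$ forward under $x\mapsto(x,H(x,\delta))$. This gives a measure $\omega_\delta$ on $X\times\Gr$. By \eqref{volume}, its mass tends to $C>0$ as $\delta\to0$. For smooth $\psi$, the integral $\int\psi\,d\omega_\delta$ is bounded, so it converges by Lemma \ref{mellin}. Hence $\omega_\delta$ converges weakly to a nonzero measure $\omega$. This measure is supported in $\mathcal T$ and does not involve $L$.

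Let $m(\lambda)=e^{-\lambda}$ for $\lambda\ge0$. Part (a) holds along every convergent sequence, so $(x,H)\mapsto e^{-\widehat L_{x,H}}(o,o)$ is continuous on $\mathcal T$. Let $\mathcal E$ be a continuous extension of it to $X\times\Gr$. By part (a) and compactness, $F_m(x,\delta)-\mathcal E(x,H(x,\delta))\to0$ uniformly in $x$ as $\delta\to0$. Therefore, for $f\in C(X)$,
\[
t^\sigma|\log t|^{-k}\Tr(fe^{-tL})\to(2\kappa)^{-k}\int f\,\mathcal E\,d\omega\qquad(t\to0).
\]
Karamata's Tauberian theorem gives the result for $f>0$, and linearity gives it for all $f$.
\end{proof}

\appendix
\section{Resolvable vector fields}\label{app}

We use Hironaka's theorem \cite{Hi} in the following form; see also \cite{At}. Let $h\not\equiv0$ be real analytic near a point of a Euclidean space. Then there are a neighborhood $V$ of the point, a real analytic manifold $Z$, and a proper analytic map $\pi:Z\to V$ with two properties. First, $\pi$ is an isomorphism over $\{h\ne0\}$. Second, each point of $Z$ is the origin of analytic coordinates in which $h\circ\pi$ is a monomial times a nonvanishing function. If $h$ is a polynomial, $V$ can be taken to be the whole space.

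\begin{proof}[Proof of Proposition \ref{classes}]
(a) Apply Hironaka's theorem to $h=\delta\sum_I\Delta_I^2$, whose zero set is $\{\delta=0\}$. By unique factorization, $\delta\circ\pi$ and $\sum\Delta_I^2\circ\pi$ are each a monomial times a unit. The second function is non-negative, so its monomial has the form $y^{2\mathbf a}$. Then $|\Delta_I\circ\pi|\lesssim|y^{\mathbf a}|$, which forces $y^{\mathbf a}$ to divide the analytic function $\Delta_I\circ\pi$. The sum of the squares of the quotients is a unit. Finally, the unit in $\delta\circ\pi$ can be absorbed, up to sign, into one coordinate.

(b) Take $\pi$ to be the identity. Each $\Delta_I$ is a power of $\delta$ times a function of $x$. By equiregularity, the least power whose coefficient is nonzero at $x$ does not depend on $x$.

(c) Fix $r$, and let $\mathcal O_r$ be the open set of those $W$ whose commutators of degree at most $r$ span. It suffices to find an open dense subset of $\mathcal O_r$ consisting of resolvable $W$; we then take the union over $r$.

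In a chart $U$, let $\jmath_W:U\to\R^D$ be the $r$-jet of $W$. Then $\Delta_I(x,\delta)=p_I(\jmath_W(x),\delta)$ for universal polynomials $p_I$. Let $\mathcal J\subset\R^D$ be the open set of jets at which the commutators span. Resolve the polynomial $\delta\sum p_I^2$, and restrict to the part over $\mathcal J\times\R$. We obtain a proper map
\[
\pi=(\pi_1,\delta):Z\to\mathcal J\times\R
\]
that is an isomorphism over $\{\delta\ne0\}$. As in (a), near each point with $\delta=0$ we have $\delta=\pm y^{\mathbf b}$ and $p_I\circ\pi=y^{\mathbf a}\widetilde p_I$, where the $\widetilde p_I$ do not all vanish. The monomial $y^{\mathbf a}$ involves only variables with $\mathbf b_i>0$. Let $Z_i\subset Z$ be the submanifold of points at which exactly $i\ge1$ local branches of $\{\delta=0\}$ meet.

Call $W$ \emph{good at} $x$ if, whenever $z\in Z_i$ and $\pi_1(z)=\jmath_W(x)$,
\[
d\jmath_W(T_xU)+d\pi_1(T_zZ_i)=\R^D .
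\]
In coordinates $y$ centered at $z$, this says that
\begin{equation}\label{submersion}
(x',z')\mapsto\big(\jmath_W(x')-\pi_1(z'),\ (y_j(z'))_{\mathbf b_j>0}\big)
\end{equation}
is a submersion at $(x,z)$. This property persists at nearby points and under small perturbations of $W$. Since $\pi$ is proper, the set of $W\in\mathcal O_r$ that are good on a given compact $U'\subset U$ is open.

This set is also dense. Near $U'$, perturb $W$ by small polynomial vector fields $w$ of degree at most $r$, cut off inside $U$. The map $(x,z,w)\mapsto\jmath_{W+w}(x)-\pi_1(z)$, with $z\in Z_i$, is a submersion already in the variable $w$. By the parametric transversality theorem, for almost every $w$ the origin is a regular value of this map as a function of $(x,z)$, for all $i$. For such $w$, the tuple $W+w$ is good on $U'$.

Cover $X$ by the interiors of finitely many sets $U'$. The $W$ that are good on all of them form an open dense subset of $\mathcal O_r$. For such a $W$, put
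\[
Z_W=\{(x,z)\in\operatorname{int}U'\times Z:\ \jmath_W(x)=\pi_1(z)\},\qquad\pi_W(x,z)=(x,\delta(z)).
\]
The map $\pi_W$ is proper, and over $\{\delta\ne0\}$ it is a diffeomorphism. By \eqref{submersion}, $Z_W$ is also a manifold of dimension $n+1$ near each point with $\delta=0$. Near such a point, the $y_j$ with $\mathbf b_j>0$ restrict to part of a coordinate system on $Z_W$. The monomial forms of $\delta$ and of the $p_I$ restrict to those required in Definition \ref{resolvable}.
\end{proof}

\end{document}
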